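\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{unthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\GW}{\mathbf{GW}}
\newcommand{\Efin}{E_{\mathrm{fin}}}
\newcommand{\Evc}{E_{\mathrm{vc}}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\wt}{\widetilde}

\title[Topological surgery for 4-manifolds]{On topological surgery for 4-manifolds with Farrell--Jones fundamental group}
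\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the topological surgery sequence of a compact 4-manifold is exact at the normal invariants whenever its fundamental group satisfies the Farrell--Jones conjectures. No condition is placed on torsion, on the orientation character, or on the Kirby--Siebenmann invariant, and the group need not be good. Examples include all hyperbolic groups, CAT(0) groups and lattices in connected Lie groups. If in addition the group has no element of order two, the entire surgery sequence is defined and exact.
\end{abstract}

\maketitle \setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

\subsection{Objectives}

Suppose a degree one normal map of compact topological 4-manifolds has vanishing surgery obstruction. Is it normally bordant to a homotopy equivalence?

Khan \cite[Theorem 4.1]{Khan}, extending work of Wall \cite[Theorem 16.6]{Wall}, Cochran--Habegger \cite{CH} and Kirby--Taylor \cite{KT}, showed that it is under three restrictions. The Kirby--Siebenmann invariant of the map must vanish, the component $\kappa_2$ of the assembly map must be injective on a certain subgroup, and a non-orientable target must satisfy further conditions. The answer is also yes when the fundamental group is good \cite{FQ,FT,KQ}. Krushkal \cite{KrAmen} has recently shown that amenable groups are good, while a proof has been announced \cite{OAI} that no group containing a non-abelian free group is good.

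Our main theorem (Theorem \ref{Thm_Main}) removes all three restrictions for every group that satisfies the Farrell--Jones conjectures. It has a version for arbitrary groups, which contains the topological part of Khan's theorem.

\subsection{Results}

Let $X$ be a compact, connected, topological 4-manifold, possibly with boundary, with fundamental group $\pi$ and orientation character $\omega$. For a decoration $q\in\{s,h\}$, consider the sequence of based sets
\begin{equation}\label{SES}
\cS^q_\TOP(X)\xrightarrow{\ \eta\ }\cN_\TOP(X)\xrightarrow{\ \sigma^q\ }L_4^q(\Z[\pi]^\omega).
\end{equation}

\begin{unthm}[\ref{Thm_Main}(1)]
If $\pi$ is a Farrell--Jones group, then \eqref{SES} is exact for both decorations.
\end{unthm}

Corollary \ref{Cor_Examples} lists groups to which this applies. Coxeter groups illustrate the gain. A non-trivial Coxeter group retracts onto $C_2$, and $L_4(\Z[C_2])$ is torsion-free, so $\kappa_2$ is not injective when $\omega=1$. Thus Khan's hypothesis fails for every spin 4-manifold with such a fundamental group. Moreover, most Coxeter groups contain non-abelian free groups.

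The method also gives Wall realization, away from the effects of 2-torsion.

\begin{unthm}[\ref{Thm_Wall}]
If $\pi$ is a Farrell--Jones group, then every element of $L_5^s(\Z[\pi]^\omega)$, multiplied by a suitable power of two, is realized on $X$. If $\pi$ has no element of order two, then every element is realized and the entire surgery sequence is exact.
\end{unthm}

We do not prove that \eqref{SES} is exact for every group, although a counterexample would now disprove one of the Farrell--Jones conjectures. We make no claim about the smooth sequence or the $s$-cobordism theorem. It is essential that the target is a manifold and not merely a Poincar\'e complex.

\subsection{Techniques}

The surgery kernel of a map between manifolds is represented by arbitrarily small spheres. If the obstruction vanishes, the Farrell--Jones conjectures provide a hyperbolic basis which is still small when measured in a proper $\pi$-complex $E$. The controlled disc theorem \cite[\S5.4]{FQ} does not apply, since the map to $E$ is not locally 1-connected: small Whitney circles bound only large discs.

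However, the size of these discs stays bounded as the control improves. We trade each intersection between two of them for a copy of $S^2\times S^2$, labelled by an element of $\pi$. The number of labels near any point of $E$ is then bounded independently of the control. In a Whitney tower of sufficiently high order every tree has a repeated label, and this makes the kernel $\pi_1$-null. A theorem of Freedman--Quinn completes the surgery.

Surgery on $\pi_1$-null kernels was used for free groups by Krushkal--Lee \cite{KL} and Cochran--Friedl--Teichner \cite{CFT}. Pigeonhole arguments on group elements go back to \cite{FT,KrExp,KQ}. The moves on Whitney towers, and the removal of trees with a repeated label, are due to Schneiderman--Teichner \cite{ST1,ST2}. Categories of increasingly controlled sequences appear in \cite{BLR}. Proposition \ref{Prop_Inj} is a hermitian version of a theorem of Bartels \cite{Bartels}, proved by descent in the spirit of \cite{CP}.

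\subsection{Language}

Normal maps are the identity on the boundary, and bordisms are relative to the boundary. The \textbf{structure set} $\cS^h_\TOP(X)$ consists of $h$-cobordism classes of homotopy equivalences to $X$, and $\cS^s_\TOP(X)$ of $s$-cobordism classes of simple ones.

A connected 4-manifold is smoothable away from a point \cite[\S8.2]{FQ}, and our surfaces are generically immersed in such a smoothing. A sphere is \textbf{framed} if its normal bundle is trivial. Every construction in a universal cover is understood to be equivariant.

Write $\Efin$ and $\Evc$ for the classifying spaces of a group for its finite and its virtually cyclic subgroups. A \textbf{Farrell--Jones group} is one for which $\Evc\to\pt$ induces isomorphisms on equivariant homology with coefficients in nonconnective $K$-theory and in $L^{\langle-\infty\rangle}$-theory, for all equivariant additive categories (with involution, in the second case). This includes group rings with $\omega$-twisted involution. The class contains free groups and is closed under subgroups, finite direct products and finite free products \cite{BL,Luck}.

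\subsection{Invariants}

We use the standard identification
\begin{equation}\label{Eqn_N}
\cN_\TOP(X)\cong H_4(X;\mathbb{L}\langle1\rangle^\omega)\cong H_0(X;\Z^\omega)\oplus H_2(X;\Z_2).
\end{equation}
Under it, extending a normal map by the identity along a codimension zero inclusion corresponds to the induced map on homology. Let $\hat\sigma(f)$ be the image of $f$ in $H_0(\pi;\Z^\omega)\oplus H_2(\pi;\Z_2)$. Then
\[
\sigma^q(f)=A^q_\pi(\hat\sigma(f)),
\]
where the assembly map $A_\pi^q=I_0+\kappa_2$ is natural in $(\pi,\omega)$. See \cite{Ranicki}, \cite[Proposition 3.6]{Davis} and \cite[\S\S1.5, 3]{Khan}.

\section{Controlled quadratic forms}

In this section $G$ is a countable group with a character $\omega:G\to\{\pm1\}$.

\subsection{Hermitian $K$-theory}

An additive category with involution has a nonconnective $K$-theory spectrum $\bK$, a quadratic $L$-theory spectrum $\bL=\bL^{\langle-\infty\rangle}$, and a quadratic Karoubi--Grothendieck--Witt spectrum $\GW$. Let $\bV$ be the fiber of the forgetful map $\GW\to\bK$. Throughout, $\bF$ is any of these four functors, and $H(F)$ is the hyperbolic form on an object $F$. We use the following facts.

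\begin{enumerate}
\item[(F1)] There is a natural cofiber sequence $\bK_{hC_2}\to\GW\to\bL$, and the composite $\bK_{hC_2}\to\GW\to\bK$ is the norm \cite{CDH2,CDH4}; see also \cite[\S2.3]{CHN}.

\item[(F2)] $\bF$ preserves equivalences and filtered colimits, takes Karoubi filtrations to cofiber sequences, and vanishes on categories with an Eilenberg swindle. For $\bK$ and $\bL$ see \cite{CP} and \cite[Theorem 5.1]{BL}. The other cases follow by (F1).

\item[(F3)] $\pi_0\GW$ is the Grothendieck group of nonsingular quadratic forms in the idempotent completion, and $\pi_1\GW$ is the abelianization of the stable isometry group of hyperbolic forms. For rings this combines cofinality \cite{CDH4}, the comparison in degrees $\leq1$ of \cite[\S1.2]{CDH3}, and the group completion theorem \cite{HS}. The general case follows by a filtered colimit over endomorphism rings.

\item[(F4)] For a finite group $H$, the group $K_i(\Z[H])$ is finitely generated if $i\leq1$ and zero if $i\leq-2$; see \cite{Carter,Luck}. By (F1), $\pi_i\GW(\Z)$ is finitely generated for $i\leq0$.

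\item[(F5)] For a finite subgroup $H\leq G$, the functor $\bF$ commutes with countable products of copies of the category of finitely generated free $\Z[H]^\omega$-modules. For $\bK$ see \cite{Carlsson}, and for $\bL$ see \cite{CP}, which applies by (F4). The other cases follow by (F1), since homotopy orbits by $C_2$ commute with products of uniformly bounded below spectra.
\end{enumerate}

We write $H_*^G(-;\bF)$ for the Davis--L\"uck homology theory \cite{DL} whose value on $G/H$ is $\pi_*\bF(\Z[H]^\omega)$. \textbf{Assembly} is the map induced by projection to a point.

\subsection{Sequences with improving control}

\begin{defn}\label{Def_C}
Let $E$ be a $G$-CW complex and $T$ a $G$-set. An object of $\cC_T(E)$ is a sequence $(B_k)_{k\geq1}$ of free $G$-sets with $G$-maps
\[
\ell:B_k\to G,\qquad t:B_k\to T,\qquad p:B_k\to E.
\]
We require that $(\ell,t)$ be finite-to-one, and that the points $\ell(b)^{-1}p(b)$ lie in a compact set independent of $k$. We call $\ell(b)$ the \textbf{label} and $p(b)$ the \textbf{position} of $b$.

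A morphism is a sequence of $G$-invariant integer matrices whose non-zero entries $(b,b')$ satisfy:
\begin{enumerate}
\item[(a)] $t(b)=t(b')$;
\item[(b)] $\ell(b)^{-1}\ell(b')$ lies in a finite set independent of $k$;
\item[(c)] the pairs $\ell(b)^{-1}(p(b),p(b'))$ approach the diagonal of $E\times E$ uniformly as $k\to\infty$.
\end{enumerate}
Sequences that agree for large $k$ are identified. The dual of a morphism is its transpose tensored with $\Z^\omega$, where the labels identify $\Z[B_k]\otimes\Z^\omega$ with $\Z[B_k]$.
\end{defn}

The set $T$ is needed only for Proposition \ref{Prop_Inj}. We write $\cC(E)$ when $T$ is a point. Its objects are sequences of finitely generated, based, free $\Z[G]$-modules.

\begin{lem}\label{Lem_Hom}
The functor $E\mapsto\pi_*\bF\cC_T(E)$ is a $G$-homology theory.
\end{lem}

\begin{proof}
The category $\cC_T(E)$ is the filtered union of its values on cocompact subcomplexes, so we may assume that $E$ is cocompact.

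Let $E=E_1\cup E_2$ be a union of subcomplexes with intersection $E_0$. The objects whose positions approach $E_2$ uniformly form a subcategory equivalent to $\cC_T(E_2)$, and it Karoubi filters $\cC_T(E)$. Every object is the sum of one over $E_1$ and one over $E_2$. A morphism between objects over $E_1$ factors through the subcategory exactly when its non-zero entries approach $E_2$. By compactness, this happens exactly when they approach $E_0$. So $\cC_T(E_1)/\cC_T(E_0)\simeq\cC_T(E)/\cC_T(E_2)$, and (F2) gives the Mayer--Vietoris property.

For a closed interval $J\subseteq[0,\infty)$, give objects an additional invariant coordinate $r:B_k\to J$. Require finiteness of the fibers of $(\ell,t)$ only over compact subsets of $J$, and require $|r(b)-r(b')|\to0$ uniformly on non-zero entries. For compact $J$ this is $\cC_T(E\times J)$. For a half-line there is an Eilenberg swindle: in the $k$th term, take the sum of the translates by $0,1/k,2/k,\ldots$. The Mayer--Vietoris argument for $[0,\infty)=[0,1]\cup[1,\infty)$ now shows that $E\times\{1\}\to E\times[0,1]$ induces an equivalence. This proves homotopy invariance.
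\end{proof}

By \cite[Theorem 6.3]{DL}, this theory is the one determined by its restriction to the orbit category. For an abelian group $A$, write $A^\infty=\prod_kA/\bigoplus_kA$.

\begin{lem}\label{Lem_Stable}
For proper, cocompact $E$ there is a natural isomorphism
\[
\pi_i\bF\cC(E)\cong H_i^G(E;\bF)^\infty.
\]
Under it, forgetting the positions in each term corresponds to assembly in each term.
\end{lem}

\begin{proof}
The constant sequences form a subcategory $\cZ(G/H)$ of $\cC(G/H)$. It is equivalent to the category of finitely generated free $\Z[H]^\omega$-modules, and $\bF\cZ$ is the coefficient system of $H^G_*(-;\bF)$. Termwise evaluation gives a natural map
\[
\bF\cC(G/H)\longrightarrow\operatorname*{colim}_m\prod_{k\geq m}\bF\cZ(G/H).
\]
Suppose $H$ is finite. Then \ref{Def_C}(b) follows from \ref{Def_C}(c), so $\cC(G/H)$ is equivalent to $\operatorname*{colim}_m\prod_{k\geq m}\cZ(G/H)$. Hence the map is an equivalence by (F2) and (F5). The homology of a cocompact $G$-CW complex commutes with products and filtered colimits of coefficients. This gives the isomorphism, and naturality for $E\to\pt$ gives the last assertion.
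\end{proof}

\subsection{Reduction to finite isotropy}

\begin{lem}\label{Lem_Line}
Suppose $T$ has finite isotropy groups. Let an infinite virtually cyclic subgroup $V\leq G$ act properly, cocompactly and isometrically on $\R$. Then $\bF\cC_T(G\times_V\R)\to\bF\cC_T(G/V)$ is an equivalence.
\end{lem}

\begin{proof}
By induction from $V$ we may assume $G=V$. Objects of $\cC_T(\R)$ live on the family of lines $Z=T\times\R$. Their labels are determined by their positions up to a bounded ambiguity, and \ref{Def_C}(b) says that $|p(b)-p(b')|$ is uniformly bounded. Call this the fine category of $Z$. Dropping \ref{Def_C}(c) gives the coarse category of $Z$, which is equivalent to $\cC_T(\pt)$. We must compare the two.

Finite groups fix points of $\R$, so there is a $V$-map $\beta:T\to\R$. Put $\rho(t,x)=|x-\beta(t)|$. Cut each line at $\beta(t)$ to obtain a family $Z'$ of closed rays. Define its fine and coarse categories in the same way, with morphisms preserving each ray. Each of the four categories is Karoubi filtered by its objects with $\rho$ uniformly bounded. We make three observations.

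First, on these bounded subcategories the functor from fine to coarse is an $\bF$-equivalence, for both $Z$ and $Z'$. Indeed, the two categories coincide on $\{\rho=0\}$. The coarse bounded category is equivalent to its part on $\{\rho=0\}$. The fine bounded category is the filtered union of its parts on $\{\rho\leq R\}$. Each of these is $\bF$-equivalent to the part on $\{\rho=0\}$, by the homotopy argument of Lemma \ref{Lem_Hom} applied to the fiberwise linear contraction.

Second, both categories of $Z'$ have an Eilenberg swindle, given by outward translation by multiples of $1/k$, with labels adjusted accordingly.

Third, $Z'\to Z$ induces an equivalence on the quotients by the bounded subcategories, in both the fine and the coarse case. This is because entries joining opposite rays have bounded $\rho$.

By the first two observations, the functor from fine to coarse is an $\bF$-equivalence on the quotients for $Z'$. By the third, the same holds for $Z$. The first observation and (F2) finish the proof.
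\end{proof}

\begin{prop}\label{Prop_Inj}
If $G$ is a Farrell--Jones group, then the assembly map $H_*^G(\Efin;\bF)\to\pi_*\bF(\Z[G]^\omega)$ is injective.
\end{prop}

\begin{proof}
Assembly from $\Evc$ is an isomorphism for $\bK$ and $\bL$, hence for $\GW$ and $\bV$ by (F1). So it suffices to show that $\Efin\to\Evc$ induces an injection.

Let $T$ be the disjoint union of the orbits $G/H$ with $H$ finite. Pullback makes $\cC_{T^{\bullet+1}}(E)$ a cosimplicial category, augmented by $\cC(E)$. Put
\[
\bF'(E)=\operatorname{Tot}\bF\cC_{T^{\bullet+1}}(E).
\]
We obtain maps $\bF\cZ\to\bF\cC\to\bF'$ of coefficient systems.

The first map is injective on the homology of each proper cocompact complex, where it is the diagonal of Lemma \ref{Lem_Stable}. So it is injective on the homology of $\Efin$.

The second map is an equivalence on $G/H$ for finite $H$. Indeed, $\cC_T(G/H)$ depends functorially on $T$ as an $H$-set, and an $H$-fixed point of $T$ supplies an extra degeneracy. So the second map is an isomorphism on the homology of $\Efin$.

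Finally, $\bF'$ preserves finite homotopy colimits, and $\R$ is a cocompact model of $\Efin$ for each infinite virtually cyclic group. By Lemma \ref{Lem_Line} and the transitivity principle for families \cite{Luck}, the map $H_*^G(\Efin;\bF')\to H_*^G(\Evc;\bF')$ is an isomorphism.

Thus $H_*^G(\Efin;\bF)\to H_*^G(\Evc;\bF')$ is injective, and it factors through $H_*^G(\Evc;\bF)$.
\end{proof}

\section{Separating immersed spheres}

Let $M$ be a compact, connected 4-manifold with fundamental group $\pi$. A \textbf{hyperbolic system} in $M$ is a finite family of pairs of framed immersed spheres whose intersection and self-intersection numbers over $\Z[\pi]$ are those of a standard hyperbolic basis. One intersection point in each pair is \textbf{distinguished}, and all other double points can be paired by Whitney discs. The system is \textbf{$\pi_1$-null} if every loop in its union is null-homotopic in $M$. We rely on the following theorem, which holds for every $\pi$.

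\begin{thm}[{Freedman--Quinn \cite[Theorem 6.1]{FQ}}]\label{Thm_FQ}
Given a $\pi_1$-null hyperbolic system in $M$, there is an $s$-cobordism relative to the boundary from $M$ to a manifold $M'$, within which the system is homotopic to a union of disjoint, framed, locally flat embedded transverse pairs in $M'$.
\end{thm}

\subsection{Whitney towers}

A \textbf{Whitney tower} consists of immersed spheres and finitely many layers of framed Whitney discs with disjoint boundaries. Each disc pairs two intersections between earlier surfaces.

Each surface has a rooted tree. That of a sphere is one edge, with the sphere as its leaf. That of a disc pairing points of $A\cap B$ is obtained by joining the roots of the trees of $A$ and $B$ to a new root edge. An unpaired point of $A\cap B$ has the unrooted tree obtained by gluing the two roots. We work in $\wt M$, so leaves are lifted spheres, and we ignore the distinguished points.

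Three operations are needed. The first two change the spheres by regular homotopy.

\begin{enumerate}
\item[(T1)] A tower can be \textbf{split} without changing its trees \cite[Lemma 13]{ST1}. All its discs are then embedded, and the interior of each contains at most one unpaired point or one boundary arc of another disc, and no other singularity. Different trees are carried by disjoint subtowers.

\item[(T2)] In a split subtower, the unpaired point can be moved to any edge of its tree, without changing the tree \cite[Lemma 14]{ST1}.

\item[(T3)] A tower extends over a parallel copy $b'$ of one of its framed spheres $b$. The resulting trees arise from the old ones by replacing an arbitrary subset of the lifts of $b$ among the leaves by the corresponding lifts of $b'$.
\end{enumerate}

To see (T3), note that a framed Whitney disc has an immersed neighborhood $W\times\R^2$ in which its two sheets are $\alpha\times\R\times0$ and $\alpha'\times0\times\R$. The parallel sheets $\alpha\times\R\times y$ and $\alpha'\times x\times\R$ are paired by $W\times(x,y)$. Take one such disc for each choice of copies of the two sheets, and proceed upward through the layers.

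\begin{prop}\label{Prop_Sep}
Consider a hyperbolic system in $M$ whose undistinguished double points are paired by framed Whitney discs with disjoint embedded boundaries. In $\wt M$, assign equivariantly to each pair $x$ of spheres a label $\ell(x)\in\pi$, and to each Whitney disc an \textbf{owner}, which is one of the pairs that its boundary runs on. Suppose there are an invariant pseudometric $d$ on the set of lifted pairs, a finite set $S\subset\pi$ containing $1$, and an integer $n\geq1$ such that:
\begin{enumerate}
\item any two pairs that meet the same Whitney disc, in its boundary or its interior, are at distance at most $1$;
\item if discs with owners $x$ and $y$ meet, then $\ell(x)^{-1}\ell(y)\in S$;
\item for every $x$, the set $\bigcup_{d(x,y)\leq2n}\ell(y)S$ has at most $n$ elements.
\end{enumerate}
Then, for some $r$, the union of the system with the $r$ standard pairs in $M\#r(S^2\times S^2)$ is regularly homotopic to a $\pi_1$-null system.
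\end{prop}

\begin{proof}
Call the given spheres \emph{old}. The \emph{site} of an old sphere is its pair, and its label is the label of that pair.

\emph{Step 1: remove the intersections between Whitney discs.}
Let $z$ be a point of $W\cap W'$, where possibly $W=W'$. Near $z$, form the connected sum with $S^2\times S^2$, with standard spheres $c,c'$. Tube $W$ into a parallel copy of $c'$, so that it meets $c$ once. Remove $z$ by tubing $W'$ along $W$ into a parallel copy of $c$. The discs remain framed, and their only new intersections are one point of $W\cap c$ and one point of $W'\cap c'$.

Let the site of $c$ be the owner of $W$, and the site of $c'$ the owner of $W'$. Give both $c$ and $c'$ the label of the owner of $W$. Do this for every orbit of points $z$. By (2), every sphere with site $y$ has its label in $\ell(y)S$.

We now have a Whitney tower in which every tree has three leaves. By (1), every tree has the following properties.
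\begin{enumerate}
\item[(A)] It has at least three leaves, and at least two of them are old.
\item[(B)] If the path between two leaves passes through $j$ trivalent vertices, then their sites are at distance at most $j$.
\end{enumerate}

\emph{Step 2: enlarge the trees.}
Let $t$ be a tree with the least number $m$ of leaves. Choose an old leaf $a$ of $t$, and let $b$ be the other sphere in its pair. By (T1) and (T2), we may assume that the unpaired point of $t$ is a point $z\in a\cap W$ at this leaf, where $W$ is a Whitney disc. Extend the tower over a parallel copy $b'$ by (T3). It meets $a$ in a copy $z'$ of the distinguished point. Choose an arc in $a$ from $z$ to $z'$ that avoids all Whitney arcs and all other intersection points, and tube $W$ to $b'$ along it. This removes $z$ and $z'$. The sphere $b'$ is now part of $W$, which is still a framed Whitney disc.

The orbit of $t$ has disappeared, and the other trees of the former tower remain. Each additional tree comes from a former tree $t'$ by grafting at one or more leaves $gb$, with $g\in\pi$. Here grafting joins the edge of $t'$ at $gb$ to the edge of $gt$ at $ga$, and deletes both leaves.

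A graft adds $m-2\geq1$ to the number of leaves, so each additional tree has more than $m$ leaves. A graft preserves (A), since $t$ has an old leaf besides the chosen one. It preserves (B) by the triangle inequality, since $ga$ and $gb$ have the same site. Thus the number of orbits of trees with $m$ leaves has decreased. After finitely many repetitions, every tree satisfies (A) and (B) and has at least $n+2$ leaves.

\emph{Step 3: find a repeated label.}
Root such a tree at a leaf. Choose a vertex with at least $n+1$ descendant leaves, each of whose two children has at most $n$. The subtree below this vertex has at most $2n$ leaves, and so fewer than $2n$ trivalent vertices. By (B), the sites of its leaves are within $2n$ of one another. By (3), two distinct leaves $i$ and $j$ have the same label.

\emph{Step 4: remove the tower.}
Split the tower, and in each tree move the unpaired point to the edge at $j$. Let $i=W_0,W_1,\ldots,W_u$ be the chain of surfaces along the path from $i$ to $j$. Thus $W_v$ pairs two points of $W_{v-1}\cap W'_{v-1}$ for some surface $W'_{v-1}$, and the unpaired point lies in $W_u\cap j$.

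Perform the Whitney move across $W_u$, moving $W_{u-1}$. Then perform the move across $W_{u-1}$, moving $W_{u-2}$, and continue downward. At each stage the disc used is framed and embedded, and its interior meets only the sheet $j$. The only intersections created that survive the process are therefore between $i$ and $j$. The remaining discs carry no unpaired points. Whitney moves across them, from the top down, remove the intersections that they pair and create none.

Now two lifted spheres meet only if their labels agree; this also holds at the distinguished points. So the label is constant on each component of the lifted system. Since $\pi$ acts freely on labels, each component has trivial stabilizer. Hence the system is $\pi_1$-null.
\end{proof}

\subsection{Small surgery kernels}

Fix a proper invariant metric on $\wt X$ and a point $x_0\in\wt X$. Given a sequence of maps $f_k:M_k\to X$ that are isomorphisms on $\pi_1$, we measure sizes in $\wt M_k$ by projecting to $\wt X$. A family is \textbf{small} if the diameters of its members tend to zero uniformly as $k\to\infty$. It is \textbf{bounded} if the diameters have a bound independent of $k$.

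\begin{defn}
A \textbf{fine sequence} consists of 2-connected degree one normal maps $f_k:M_k\to X$ and a nonsingular quadratic form $P$ in $\cC(\wt X)$, such that the following hold for all large $k$.
\begin{enumerate}
\item[(P1)] $P_k$ is the kernel form of $f_k$, with a basis in Wall's preferred class.
\item[(P2)] Each basis element $b$ is represented by a framed immersed sphere $s_b\subset\wt M_k$. There is an immersed dual sphere $s_b'$ which meets $\bigcup_{b'}s_{b'}$ in a single point, lying on $s_b$. The sets $s_b\cup s'_b$ lie over small balls about the points $p(b)$.
\item[(P3)] For each $R$ there is an $R'$, independent of $k$, such that every map of $S^0$ or $S^1$ to $\wt M_k$ of diameter at most $R$ has a null-homotopy of diameter at most $R'$.
\end{enumerate}
\end{defn}

The constant sequence of identity maps, with $P=0$, is fine. The next lemma is controlled surgery below the middle dimension; compare \cite{FP}.

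\begin{lem}\label{Lem_Fine}
If $X$ is smooth, then every element of $\cN_\TOP(X)$ is represented by all the terms of some fine sequence.
\end{lem}

\begin{proof}
A normal invariant with $\ks=0$ has a smooth representative \cite[Proposition 2.1]{Khan}. Any other is obtained from one of these by connected sum with the $E_8$-manifold. That summand is simply connected and can be mapped to a point. It adds to the kernel an orthogonal summand at a single position, which we include before choosing the spheres below. So consider a smooth normal map.

Choose triangulations of $X$ with mesh tending to zero, and make the map transverse to the $k$th one. Perform surgery on the preimages of the simplices, relative to their boundaries and in order of increasing dimension. We obtain a normally bordant map $f_k$ for which the preimage of each simplex is connected and that of each 4-simplex is simply connected.

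By van Kampen's theorem, if $Z\subset\wt X$ is a connected union of 4-simplices, then its preimage is connected and has the same fundamental group as $Z$. Apply this to the 4-simplices that meet a null-homotopy in $\wt X$. We obtain (P3), and also:
\begin{equation}\label{Eqn_LC}
\text{small maps of $S^0$ and $S^1$ to $\wt M_k$ have small null-homotopies.}
\end{equation}

Triangulate the $M_k$ with small simplices. The chain complexes of the universal covers define complexes $C(M)$ and $C(X)$ in $\cC(\wt X)$. Let $D$ be the desuspended cone of $f_*:C(M)\to C(X)$. The dual cell proof of Poincar\'e duality and the naturality of cap products are local, so they hold in $\cC(\wt X)$. The usual Umkehr map therefore splits $f_*$ and yields an equivalence $D^{4-*}\simeq D$ in this category. On the kernels, it induces the inverse of the intersection form.

By \eqref{Eqn_LC}, the relative 2-skeleton of the mapping cylinder of $f_k$ has a small deformation into $M_k$. So the identity of $D$ is homotopic to a chain map that vanishes in degrees $\leq1$. By duality, it is also homotopic to one that vanishes in degrees $\geq3$. Their composite $e$ is concentrated in degree $2$, and $1-e=\partial h+h\partial$ for some $h$. Since $e\partial=0=\partial e$, we get $e(1-e)e=0$. Hence $e^2$ is an idempotent homotopic to the identity. In the idempotent completion, $D$ is thus the sum of a contractible complex and $Q=\operatorname{im}(e^2)$, placed in degree $2$.

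A chain contraction gives an isomorphism $Q\oplus D_{\mathrm{odd}}\cong D_{\mathrm{even}}$. In each term, this defines the stable basis of the kernel for which the torsion of $D$ vanishes, which is the preferred one. Add a copy of $S^2\times S^2$ to $M_k$ at the position of each orbit of basis elements of $D_{\mathrm{odd}}$. The kernel becomes
\[
P=Q\oplus D_{\mathrm{odd}}\oplus D_{\mathrm{odd}}^*\cong D_{\mathrm{even}}\oplus D_{\mathrm{odd}}^*.
\]
Its basis is preferred, and both the basis and its dual under the intersection form are represented by small cycles near their positions.

Represent these cycles by surfaces. By \eqref{Eqn_LC} we can connect and compress them to small spheres $s_b$ and $s'_b$. Kernel classes have stably trivial normal bundles, so local kinks make the $s_b$ framed. Their double points define a quadratic form in $\cC(\wt X)$, which is nonsingular by the duality above.

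It remains to make the $s'_b$ geometric duals. Their excess intersections with the spheres $s_{b'}$ cancel algebraically, so by \eqref{Eqn_LC} they are paired by small framed Whitney discs. By finger moves, push each sphere $s_{b''}$ off the interior of each disc, across the boundary arc that lies on $s_{b'}$. Then move the spheres $s'_b$ across the discs. These are small regular homotopies, and they create intersections only within the family $\{s_b\}$ and within the family $\{s'_b\}$. This gives (P2).
\end{proof}

\subsection{From control to separation}

\begin{prop}\label{Prop_Geom}
Let $(f_k,P)$ be a fine sequence, and let $\wt X\to E$ be an equivariant map to a proper, cocompact $\pi$-CW complex. Let
\[
\theta:H(F')\longrightarrow P\oplus H(F)
\]
be an isometry in $\cC(E)$. Then, for large $k$, the hyperbolic basis given by $\theta_k$ is represented in $M_k\#(\operatorname{rank}F_k)(S^2\times S^2)$ by a system satisfying the hypotheses of Proposition \ref{Prop_Sep}.
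\end{prop}

\begin{proof}
For each basis element $b$ of $F_k$, place the corresponding summand $S^2\times S^2$ near $\ell(b)x_0$, away from the spheres of (P2), and map it to a point. Its standard spheres meet only each other, and parallel copies serve as their geometric duals. Property (P3) persists. So every basis element $b$ of $P_k\oplus H(F_k)$ has a sphere $s_b$ and a geometric dual, both at bounded distance from $\ell(b)x_0$.

Choose a proper invariant metric $d_E$ on $E$, and let $p$ now denote position in $E$. There are positive numbers $\varepsilon_k\to0$ such that $d_E(p(b),p(b'))\leq\varepsilon_k$ whenever $s_b$ meets $s_{b'}$, and such that the non-zero entries of $\theta_k$ join positions at most $\varepsilon_k$ apart.

Let $e$ be a basis element of $H(F'_k)$. Choose a point near $\ell(e)x_0$, and join it by arcs to the spheres $s_b$ that occur in $\theta_k(e)$. By \ref{Def_C}(b) and (P3), the arcs can be taken bounded. By general position, they meet the spheres and each other only at the prescribed endpoints. Let $Y_e$ be the union of these arcs and spheres. It is bounded, and
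\begin{equation}\label{Eqn_Y}
Y_e\cap Y_{e'}\neq\varnothing\quad\Longrightarrow\quad d_E(p(e),p(e'))\leq3\varepsilon_k.
\end{equation}

Let $Y$ be the union of all the spheres $s_b$ and all the arcs. Choose an invariant regular neighborhood $U$ of $Y$ so thin that the induced neighborhoods $U_e$ of disjoint sets $Y_e$ are disjoint. Represent $\theta_k(e)$ in the interior of $U_e$ by tubing together parallel copies of the $s_b$. Since $\theta_k$ is an isometry, we obtain a hyperbolic system. Each of its pairs inherits a label and a position from $F'_k$. Choose disjoint embedded Whitney circles for the undistinguished double points.

Consider such a circle, lying on the spheres for $e$ and $e'$. Push it off the 2-complex $Y$ by general position, and then radially out to $\partial U$. The resulting annulus lies in $U_e\cup U_{e'}$. By (P3), its outer boundary bounds a bounded disc. This disc misses the arcs by general position, and tubing into the geometric duals makes it miss every $s_b$. Since it now misses $Y$, we can push it radially out of the interior of $U$. The annulus and the disc together form a bounded Whitney disc. Boundary twists make it framed, at the cost of intersections with the sphere for $e$.

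If the sphere for $e''$ meets this Whitney disc, then $Y_{e''}$ meets $Y_e\cup Y_{e'}$. Also $Y_e$ meets $Y_{e'}$. So \eqref{Eqn_Y} gives hypothesis (1) of Proposition \ref{Prop_Sep} for
\[
d(x,y)=d_E(p(x),p(y))/(9\varepsilon_k).
\]
A Whitney disc with owner $x$ lies at bounded distance from $\ell(x)x_0$. So hypothesis (2) holds for a finite set $S$ independent of $k$.

Finally, there is a compact set $K\subset E$, independent of $k$, with $p(y)\in\ell(y)K$ for every pair $y$. Since the action is proper and cocompact, there is an integer $n_0$ such that any ball of radius $1$ in $E$ meets $gK$ for at most $n_0$ elements $g\in\pi$. Put $n=n_0|S|$, which does not depend on $k$. Hypothesis (3) holds as soon as $18n\varepsilon_k\leq1$.
\end{proof}

\section{Topological surgery for 4-manifolds}

\begin{thm}\label{Thm_Main}
Let $X$ be a compact, connected, topological 4-manifold with fundamental group $\pi$ and orientation character $\omega$, and let $q\in\{s,h\}$.
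\begin{enumerate}
\item If $\pi$ is a Farrell--Jones group, then the sequence
\[
\cS^q_\TOP(X)\xrightarrow{\ \eta\ }\cN_\TOP(X)\xrightarrow{\ \sigma^q\ }L_4^q(\Z[\pi]^\omega)
\]
is exact.
\item Let $\pi$ be arbitrary, and let $\phi:\Gamma\to\pi$ be a homomorphism from a finitely presented Farrell--Jones group, equipped with the character $\omega\circ\phi$. If $f\in\cN_\TOP(X)$ satisfies $\hat\sigma(f)\in\phi_*(\ker A^q_\Gamma)$, then $f$ lies in $\eta(\cS^q_\TOP(X))$.
\end{enumerate}
\end{thm}

\begin{thm}\label{Thm_Wall}
Suppose $\pi$ is a Farrell--Jones group, and let $z\in L_5^s(\Z[\pi]^\omega)$. For some $j\geq0$, the element $2^jz$ is the surgery obstruction of a normal bordism from the identity of $X$ to a simple homotopy equivalence. If $\pi$ has no element of order two, then one can take $j=0$, and the surgery sequence
\[
\cN_\TOP(X\times I)\to L_5^s(\Z[\pi]^\omega)\to\cS^s_\TOP(X)\to\cN_\TOP(X)\to L_4^s(\Z[\pi]^\omega)
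\]
is defined and exact.
\end{thm}

The known cases of the Farrell--Jones conjectures give unconditional examples.

\begin{cor}\label{Cor_Examples}
Suppose $\pi$ is a subgroup of a group built, by finite free and direct products, from hyperbolic groups, finite-dimensional CAT(0) groups, virtually solvable groups, lattices in almost connected Lie groups, 3-manifold groups, and mapping class groups of surfaces. Then \eqref{SES} is exact for every $\omega$ and both decorations.
\end{cor}

The next statement makes no assumption on the group.

\begin{cor}\label{Cor_Any}
If $\hat\sigma(f)=0$, then $f$ is normally bordant to a simple homotopy equivalence, whatever the value of $\ks(f)$. In particular, \eqref{SES} is exact if $X$ is orientable and $\kappa_2:H_2(\pi;\Z_2)\to L^q_4(\Z[\pi])$ is injective.
\end{cor}

\begin{rem}
Under each of Khan's three hypotheses, the conditions $\sigma^h(f)=0$ and $\ks(f)=0$ force $\hat\sigma(f)=0$; see \cite[\S3]{Khan}. So Corollary \ref{Cor_Any} contains \cite[Theorem 4.1(2)]{Khan}. That theorem pairs $\cS^s$ with $L^h$. In general the decorations must match, because Hambleton and \"Unl\"u \cite{HU} have found groups for which the kernel of $\kappa_2$ depends on the decoration.
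\end{rem}

Our last corollary was proved for good groups by Kasprowski, Nicholson and Vesel\'a \cite[Theorem D]{KNV}.

\begin{cor}\label{Cor_Stable}
Let $M$ and $X$ be closed, connected, topological 4-manifolds with Farrell--Jones fundamental group. Suppose they become (simple) homotopy equivalent after connected sum with copies of $S^2\times S^2$. Then $M$ is stably homeomorphic to a manifold that is (simple) homotopy equivalent to $X$.
\end{cor}

\subsection{Proofs for smooth targets}

\begin{proof}[Proof of Theorem \ref{Thm_Main}(1) for smooth $X$]
Suppose $\sigma^q(f)=0$. By Lemma \ref{Lem_Fine}, represent $f$ by a fine sequence $(f_k,P)$. Each $P_k$ is stably hyperbolic, by a simple isometry if $q=s$.

\emph{First we find a controlled hyperbolic basis.}
Choose an object $F_0$ of $\cC(\wt X)$ whose terms have half the ranks of those of $P$. By Lemma \ref{Lem_Stable}, the class $[P]-[H(F_0)]$ corresponds to a sequence of elements
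\[
x_k\in H_0^\pi(\wt X;\GW),
\]
and these assemble to zero for large $k$. By Proposition \ref{Prop_Inj}, they vanish in the homology of $\Efin$. The group $H_0^\pi(\wt X;\GW)$ is finitely generated, by (F4) and the Atiyah--Hirzebruch spectral sequence. Hence they all vanish in the homology of one connected, cocompact subcomplex $E\subset\Efin$ containing the image of $\wt X$.

By Lemma \ref{Lem_Stable} again, $[P]=[H(F_0)]$ in $\pi_0\GW\cC(E)$. Every nonsingular quadratic form in the idempotent completion is an orthogonal summand of the hyperbolic form on an object of $\cC(E)$. So (F3) gives an isometry
\[
\theta:H(F')\longrightarrow P\oplus H(F)\quad\text{in }\cC(E).
\]

\emph{Next, if $q=s$, we make the terms of $\theta$ simple.}
The source and target of $\theta_k$ have equal rank. Match up their basis elements of label $1$, and join matched positions by paths in a fixed finite subcomplex of $E$. Subdivide the paths into steps of size tending to zero. Let $Z$ be the object with a basis element of label $1$ at each interior subdivision point. Shifting along the paths gives an isomorphism
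\[
\varsigma:H(F')\oplus Z\longrightarrow P\oplus H(F)\oplus Z
\]
of underlying objects, whose terms are permutation matrices. By Lemma \ref{Lem_Stable}, the automorphism $\varsigma^{-1}(\theta\oplus1)$ corresponds to a sequence $t_k\in H_1^\pi(E;\bK)$. The assembly of $t_k$ represents the Whitehead torsion of $\theta_k$.

Comparing $\theta_k$ with a simple stable hyperbolic basis of $P_k$ gives an isometry $\alpha_k$ of a hyperbolic form over $\Z[\pi]^\omega$, with the same Whitehead torsion as $\theta_k$. The units $\pm g$ are assembled from $H_1^\pi(\wt X;\bK)$. After changing $t_k$ by such a class, we may assume that it assembles to $[\alpha_k]\in K_1(\Z[\pi])$. Consider the exact sequence
\[
H_1^\pi(E;\GW)\longrightarrow H_1^\pi(E;\bK)\xrightarrow{\ \partial\ }H_0^\pi(E;\bV).
\]
Since $\alpha_k$ is an isometry, $\partial t_k$ assembles to zero. By Proposition \ref{Prop_Inj}, it vanishes in the homology of $\Efin$. The middle group is finitely generated by (F4). So, after one enlargement of $E$, we have $\partial t_k=0$ for all large $k$.

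Lift the $t_k$ to $H_1^\pi(E;\GW)$. By Lemma \ref{Lem_Stable} and (F3), the sequence of lifts is represented by an isometry $\beta$ of a hyperbolic form in $\cC(E)$. Replace $\theta$ by $\theta\oplus\beta^{-1}$. Then $\theta_k$ is simple for large $k$.

\emph{Finally we do surgery.}
Fix a large $k$. By Propositions \ref{Prop_Geom} and \ref{Prop_Sep}, a stabilization of $f_k$ has a kernel basis represented by a $\pi_1$-null hyperbolic system. This basis is preferred if $q=s$. Extend the normal map over the $s$-cobordism of Theorem \ref{Thm_FQ}. At the other end, the basis is represented by disjoint embedded transverse pairs. Surgery on one sphere of each pair preserves the fundamental group and kills the kernel. By \cite[Chapter 5]{Wall}, the result is a homotopy equivalence normally bordant to $f$, and it is simple if $q=s$.
\end{proof}

\subsection{Proofs for topological targets}

\begin{proof}[Proof of Theorem \ref{Thm_Main}]
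Part (1) is the case $\Gamma=\pi$ of part (2). So suppose $\hat\sigma(f)=\phi_*(y)$ with $A_\Gamma^q(y)=0$.

Choose a finite 2-complex $K$ with fundamental group $\Gamma$, and a map $K\to X$ inducing $\phi$. Lift $y$ to a class $y'\in H_0(K;\Z^\omega)\oplus H_2(K;\Z_2)$. Under \eqref{Eqn_N}, the image of $y'$ differs from $f$ by an element of the kernel of $H_2(X;\Z_2)\to H_2(\pi;\Z_2)$. Such an element is spherical. After wedging a 2-sphere onto $K$, we may therefore assume that $y'$ maps to both $y$ and $f$.

Put $K\to X$ in general position in a smooth part of the interior. Its image is $K$ with finitely many pairs of points identified. So a regular neighborhood $N$ of the image is a compact smooth 4-manifold whose fundamental group is the free product of $\Gamma$ and a free group. This is a Farrell--Jones group.

The image of $y'$ in $\cN_\TOP(N)$ has vanishing surgery obstruction, by naturality of assembly. By the smooth case, it is represented by a homotopy equivalence $N'\to N$ that is the identity on the boundary, and simple if $q=s$. Extend it by the identity over the rest of $X$. By the gluing theorem and the sum formula for torsion, the result is a homotopy equivalence, simple if $q=s$. Its normal invariant is $f$.
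\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Examples}]
These are Farrell--Jones groups \cite[Chapter 16]{Luck}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Any}]
Take $\Gamma=1$ in Theorem \ref{Thm_Main}(2). If $\omega=1$, then $I_0$ and $\kappa_2$ land in complementary summands of $L_4^q(\Z[\pi])$, and $I_0$ is injective. So $A_\pi^q$ is injective when $\kappa_2$ is.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Stable}]
Compose the given equivalence with the collapse onto $X$. This is a 2-connected normal map from a stabilization of $M$, and its surgery obstruction vanishes. By Theorem \ref{Thm_Main}, it is normally bordant to a (simple) homotopy equivalence $X'\to X$. The sources of normally bordant 2-connected maps are bordant over their common normal 1-type. So they are stably homeomorphic, by \cite[Theorem C]{Kreck}.
\end{proof}

\subsection{Proof of realization}

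\begin{proof}[Proof of Theorem \ref{Thm_Wall}]
Put $R_*(\bF)=H_*^\pi(\Evc,\Efin;\bF)$. For an infinite virtually cyclic group, the corresponding relative term in $\bL$-theory is zero if the group maps onto $\Z$. Otherwise it consists of UNil groups, which are 2-primary torsion \cite{Cappell,Luck}. In $\bK$-theory, the relative term of $C\rtimes\Z$, with $C$ finite, consists of twisted Nil groups of $\Z[C]$. These vanish after inverting $|C|$ \cite{KuT}.

By the transitivity principle, $R_*(\bL)[1/2]=0$. If $\pi$ has no element of order two, then $R_*(\bL)=0$ and $R_*(\bK)$ is odd torsion. In that case $R_*(\GW)$ is odd torsion by (F1).

Represent $z$ by a simple isometry $\alpha$ of a hyperbolic form. Let $\bar\alpha\in R_1(\GW)$ be the image of its class in $\pi_1\GW(\Z[\pi]^\omega)\cong H_1^\pi(\Evc;\GW)$. Since $\alpha$ is simple, $\bar\alpha$ maps to zero in $R_1(\bK)$. By (F1), the map $R_1(\GW)[1/2]\to R_1(\bK)[1/2]$ is injective. Hence $2^j\bar\alpha=0$ for some $j$, and we can take $j=0$ if $\pi$ has no element of order two.

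So $2^j[\alpha]$ is assembled from a class in $H_1^\pi(E;\GW)$, for a cocompact subcomplex $E\subset\Efin$ containing the image of $\wt X$. By Lemma \ref{Lem_Stable} and (F3), the constant sequence at this class is represented by an isometry $\theta$ of a hyperbolic form in $\cC(E)$. For large $k$, the term $\theta_k$ agrees stably with $\alpha^{2^j}$ up to commutators, and commutators are elementary. So $\theta_k$ is simple and represents $2^jz$.

Apply Proposition \ref{Prop_Geom} to $\theta$ and the constant sequence of identity maps. Then apply Proposition \ref{Prop_Sep} and Theorem \ref{Thm_FQ}. Stack the trace of the trivial 1-surgeries on $X$, the resulting $s$-cobordism, and the trace of the surgeries on one sphere of each embedded pair. As in \cite[Theorem 6.5]{Wall}, this is a normal bordism to a simple homotopy equivalence, and its obstruction is represented by $\theta_k\oplus1$.

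If $\pi$ has no element of order two, the same construction realizes every element of $L_5^s$ on the source of every structure on $X$. That the resulting action is well defined on $s$-cobordism classes, and that the sequence is exact at $L_5^s$ and at $\cS^s_\TOP(X)$, follow as usual from surgery in dimension five \cite[\S11.3]{FQ}. Exactness at $\cN_\TOP(X)$ is Theorem \ref{Thm_Main}.
\end{proof}

\begin{rem}
Finite isotropy is used geometrically in the count of labels that ends the proof of Proposition \ref{Prop_Geom}. That count fails for infinite virtually cyclic isotropy. Proposition \ref{Prop_Inj} avoids the difficulty at the normal invariants, but we do not know whether the power of two in Theorem \ref{Thm_Wall} can always be removed.
\end{rem}

\end{document}
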